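\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\bq}{\mathbf q}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bT}{\mathbf T}
\newcommand{\bV}{\mathbf V}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{definition}{Definition}

\title[A priori estimates for a singular cooperative system]{Sharp a priori estimates for the free boundary of a singular cooperative system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider maps minimising $\int(|\nabla\bu|^2+2|\bu|)$. The regular part of their free boundary is known to be an analytic hypersurface. We prove that its second fundamental form is bounded in $L^p$, up to the singular set, for every $p<1$. The bound depends on the solution only through $\sup|\bu|$, and corresponding bounds hold for derivatives of all orders. The range of $p$ is optimal: even the weak $L^1$ estimate fails. We also cover the whole degenerate free boundary, singular points included, by smooth graphs of size $\rho$, up to a set of measure $C\rho^p$.
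\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
This paper concerns the free boundary of the system
\begin{equation}\label{system}
\Delta\bu=\frac{\bu}{|\bu|}\chi_{\{|\bu|>0\}},\qquad \bu:\R^n\supset B_1\to\R^m,\quad n\ge2,\ m\ge1,
\end{equation}
whose solutions are the local minimisers of $\int(|\nabla\bu|^2+2|\bu|)$. For $m=1$ this is the two-phase membrane problem, and its nonnegative solutions solve the classical obstacle problem.

Let $\Gamma(\bu)$ be the relative boundary of $\{|\bu|>0\}$, and let $\Gamma_0(\bu)=\Gamma(\bu)\cap\{\nabla\bu=0\}$. A point of $\Gamma_0(\bu)$ is \emph{regular} if some blow-up there is a half-space solution $\frac12\max(x\cdot\nu,0)^2\be$. The main theorem of Andersson, Shahgholian, Uraltseva and Weiss \cite{ASUW} says that the set $\cR_\bu$ of regular points is locally a $C^{1,\beta}$-surface. Fotouhi and Koch \cite{FK} showed that it is analytic. Recently Du, Tang and Wang \cite{DTW} proved that $\bu\in W^{2,\infty}_{\rm loc}$.

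These theorems on $\cR_\bu$ hold in a neighbourhood of uncontrolled size. They do not limit the curvature which accumulates near singular points, or around small and thin components of $\{\bu=0\}$. For the classical obstacle problem, the shape of the regular part near certain singular points is described in \cite{ESW}, and the singular set has been studied by higher order expansions in \cite{FS,FRS,FZ}. In particular Franceschini and Zato\'n \cite{FZ} cover it by a smooth hypersurface, up to a set of dimension $n-2$. We know of no a priori integral bound for the second fundamental form, even in that case.

For minimal surfaces and Bernoulli problems, such bounds come from quantitative stratification \cite{CN,NV,EE}, and rest on the smallness of the singular set. Here the singular set can have the same dimension as the free boundary.

\subsection{Main Result and Plan of the paper}
Let $A$ be the second fundamental form of $\cR_\bu$. Our main result (Theorem \ref{main}) is that every solution with $|\bu|\le M$ in $B_1$ satisfies
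\begin{equation}\label{mainest}
\int_{\cR_\bu\cap B_{1/2}}\big(|\nabla^{l-1}A|+|D^{l+2}\bu|\big)^{p/l}\,d\cH^{n-1}\le C(n,m,l,p,M)
\end{equation}
for all integers $l\ge1$ and all $0<p<1$. The derivatives of $\bu$ are taken from the side $\{|\bu|>0\}$. No flatness or energy condition is imposed.

Theorem \ref{graphs} also includes the singular points: for every $\rho$, the set $\Gamma_0(\bu)\cap B_{1/2}$ is covered by $C\rho^{1-n}$ graphs of size $\rho$ with scale-invariant $C^{l+1}$ bounds, up to a set of measure $C\rho^p$. Both statements fail for $p=1$, for all $n$ and $m$ (Proposition \ref{example}). We do not decide whether each individual solution has locally finite total curvature.

The main difficulty lies near the singular solutions $\frac12(x_n)_+^2\be^++\frac12(x_n)_-^2\be^-$. In Section \ref{slin} we linearise the energy around curved versions of these. Polynomial approximate solutions of this kind were used for the scalar problem in \cite{FRS,FZ}, where the linearised problem is the Signorini problem (see also \cite{FS,SY}). For the system, the rotation of $\bu/|\bu|$ across a thin layer produces an additional energy $\int_{\{x_n=0\}}b\,h^{3/2}$.

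Section \ref{stools} collects tools. In Section \ref{sthin} we bound the dimension of the set where the linearised solution changes sign, and in Section \ref{simp} we improve flatness at all other points. Section \ref{sdecay} combines this with cone splitting and energy drop arguments taken from \cite{CN,NV}. The main results are proved in Section \ref{sreg}, and the Appendix contains the counterexample. Neither a classification of homogeneous solutions nor uniqueness of singular blow-ups is needed.

\subsection{Notation}
We write $x=(x',x_n)$, $t_\pm=\max(\pm t,0)$, $B_r^\pm=B_r\cap\{\pm x_n>0\}$ and $B_r'=B_r\cap\{x_n=0\}$. ``The plane'' is $\{x_n=0\}$, and ``even'' refers to $x_n$. We set $\bu_{z,r}(x)=\bu(z+rx)/r^2$. With $\omega(\xi)=\xi/|\xi|$ and $\omega(0)=0$, the system reads $\Delta\bu=\omega(\bu)$. Dimension means Hausdorff dimension.

\section{The Linearised Energy}\label{slin}

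Fix an integer $N\ge2$, to be chosen in Section \ref{sdecay}. Constants may depend on $n,m,N$.

\begin{definition}
Let $0<\eta<1$. A \emph{two-sided $\eta$-model} is a map
$$\bv=\tfrac12d_+^2\,\ba^++\tfrac12d_-^2\,\ba^-,$$
where $d$ is a real polynomial of degree at most $N+1$ with $|d(0)|\le1=|\nabla d(0)|$, the $\ba^\pm$ are $\R^m$-valued polynomials of degree at most $N$, and in $B_1$
\begin{align}
&|D^{j+1}d|+|D^j\ba^\pm|\le\eta^{j/N}\quad(1\le j\le N),\label{coef}\\
&\ba^\pm\ne0,\qquad|\Delta(\tfrac12d^2\ba^\pm)-\omega(\ba^\pm)|\le\eta.\label{resid}
\end{align}
In a \emph{one-sided} $\eta$-model $\ba^-\equiv0$, and \eqref{resid} is required only of $\ba^+$. A solution is \emph{$\eta$-flat} in $B_r(z)$ if $|\bu_{z,r}-\bv|\le\eta$ in $B_1$ for some $\eta$-model $\bv$. By convention every solution is $\eta$-flat if $\eta\ge1$.
\end{definition}

Put $\kappa=\eta^{1/N}$ and $\omega^\pm=\omega(\ba^\pm)$. For small $\eta$, expanding the Laplacian in \eqref{resid} gives
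\begin{equation}\label{norm}
|\nabla d|^2|\ba^\pm|=1+O(\eta+\kappa|d|).
\end{equation}
The map $\bv$ is unchanged by $(d,\ba^\pm)\mapsto(\lambda d,\lambda^{-2}\ba^\pm)$. So if $|\nabla d(0)|$ is merely close to $1$, we can normalise it at the cost of a constant factor in $\eta$. We do this without comment.

Since $\omega$ is monotone, Kato's inequality gives, for every solution $\bu$ and every $\bV\in W^{2,\infty}$,
\begin{equation}\label{kato}
\Delta|\bu-\bV|\ge-|\Delta\bV-\omega(\bV)|.
\end{equation}

\begin{definition}
Let $b\ge0$ be a polynomial on the plane. An even function $h\in W^{1,2}_{\rm loc}$ with nonnegative trace on the plane is a \emph{$b$-minimiser} if it locally minimises
$$J_b(h)=\int|\nabla h|^2+\int_{\{x_n=0\}}b\,h^{3/2}$$
among functions with nonnegative trace. It is an \emph{$\infty$-minimiser} if its trace vanishes and it is harmonic off the plane.
\end{definition}

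A \emph{flat sequence} consists of solutions $\bu_k$ in $B_1$ and $\eta_k$-models $\bv_k$, all one-sided or all two-sided, such that $|\bu_k-\bv_k|\le\eta_k\to0$, $d_k\to x_n$ and $\ba_k^\pm\to\be^\pm$. By \eqref{norm} the $\be^\pm$ are unit vectors, except that $\be^-=0$ in the one-sided case. We often drop the index from $\eta_k,d_k,\ba_k^\pm$. Let
$$\bw_k=\frac{\bu_k-\bv_k}{\eta},\qquad\bff_k^\pm=\frac{\omega^\pm-\Delta(\frac12d^2\ba^\pm)}{\eta}.$$
On the side $\pm$, the symbol $\perp$ denotes the component orthogonal to $\be^\pm$.

\begin{thm}\label{lin}
Along a subsequence of any flat sequence, $\bff_k^\pm$ converge uniformly to polynomials $\bff^\pm$, and $\bw_k\to\bw$ in $L^2(B_1)$, and in $C^1_{\rm loc}(B_1^\pm)$ if $\be^\pm\ne0$. Moreover
$$\bw=(h+x_ng)\be^\pm+\tfrac12x_n^2\by^\pm\quad\text{in }B_1^\pm,$$
where $g,\by^\pm$ are analytic in $B_1$, $|h|+|g|+|\by^\pm|\le C$ in $B_{3/4}$, and
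\begin{equation}\label{lineq}
\Delta\big(x_ng\,\be^\pm+\tfrac12x_n^2\by^\pm\big)-(\by^\pm)^\perp=\bff^\pm\quad\text{in }B_1.
\end{equation}
In the one-sided case $h=0$ and $\by^-=0$. In the two-sided case $h$ is a $b$-minimiser, where $b$ is a nonnegative polynomial or $\infty$, and $b=\infty$ if $\be^+\ne\be^-$.
\end{thm}

\begin{proof}
{\bf Step 1: Compactness.}
We have $|\bff_k^\pm|\le1$ and, by \eqref{coef}, $D^{N+1}\bff_k^\pm=O(\kappa)$. So a subsequence converges to polynomials of degree at most $N$, bounded by $1$. On $\{d=0\}$ the vector $\bff_k^\pm$ is parallel to $\ba^\pm$. Hence $(\bff^\pm)^\perp$ is divisible by $x_n$.

Let $\bff_k=\bff_k^\pm$ on $\{\pm d>0\}$. Then
\begin{equation}\label{wk}
\Delta\bw_k=\eta^{-1}\big(\omega(\bu_k)-\omega(\bv_k)\big)+\bff_k.
\end{equation}
Define
$$G_k(x,\xi)=2\eta^{-2}\big(|\bv_k+\eta\xi|-\omega(\bv_k)\cdot(\bv_k+\eta\xi)\big),\qquad\cE_k(\bz)=|\nabla\bz|^2+G_k(x,\bz).$$
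The function $G_k$ is nonnegative and convex in $\xi$. Since $\bu_k$ is a minimiser, $\bw_k$ locally minimises $\int(\cE_k(\bz)+2\bff_k\cdot\bz)$. By \eqref{wk}, $\bw_k\cdot\Delta\bw_k\ge\frac12G_k(x,\bw_k)-1$. As $|\bw_k|\le1$, it follows that $\cE_k(\bw_k)$ is bounded in $L^1_{\rm loc}$. So we may assume that $\bw_k\to\bw$ in $L^2$ and weakly in $W^{1,2}_{\rm loc}$.

If $\be^-=0$, then $G_k=2|\xi|/\eta$ on $\{d<0\}$, so $\bw=0$ in $B_1^-$. If $\be^\pm\neq0$, then $|\Delta\bw_k|\le C/d^2$ on $\{\pm d>0\}$. Thus the convergence is in $C^1_{\rm loc}(B_1^\pm)$. Writing $\bw=w\be^\pm+\bq$ with $\bq=\bw^\perp$, we obtain
$$\Delta w=\bff^\pm\cdot\be^\pm,\qquad\Delta\bq=2x_n^{-2}\bq+(\bff^\pm)^\perp\qquad\text{in }B_1^\pm.$$

{\bf Step 2: On each side, $\bq/x_n^2$ extends analytically to $B_1$.}
The function $\bz=\bq/x_n^2$ solves $x_n\Delta\bz+4\partial_n\bz=(\bff^\pm)^\perp/x_n$. This equation has a polynomial solution, because $x_n\partial_n^2+4\partial_n$ maps $x_n^{j+1}$ to $(j+1)(j+4)x_n^j$, while the tangential Laplacian lowers the degree in $x'$. Subtract it and put $x_n=\pm|Y|$ with $Y\in\R^5$. The result is harmonic in $(x',Y)$ for $Y\ne0$ and bounded by $C|Y|^{-2}=o(|Y|^{-3})$. The singularity is therefore removable. This proves the claim, with interior bounds depending only on $n,m,N$.

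{\bf Step 3: Lower bound for the energy in the two-sided case.}
We use the coordinates $(x',t)$ with $t=d(x)$, which tend smoothly to the identity. Let $\theta_k(x')$ be the value of $\omega^+-\omega^-$ at $t=0$. By \eqref{coef} and the chain rule, $D^j\theta_k=O(\kappa^j)$. Hence $\eta^{-1/4}\theta_k$ differs by $O(\eta^{3/4})$ from a polynomial of degree less than $N$. Let
$$c_*=\min\Big\{\int_0^\infty\Big(Y'^2+\frac{Y^2}{1+\tau^2/2}\Big)d\tau:\ Y(0)=1\Big\}>0.$$
This is also the infimum over compactly supported smooth $Y$, and the limit of the corresponding minima on $(0,R)$ as $R\to\infty$. Along a subsequence there are two possibilities. Either $\eta^{-1/4}\theta_k$ converges uniformly to a polynomial $\bT$, and we put $b=\frac12c_*|\bT|^2$. Or $\eta^{-1/4}|\theta_k|\to\infty$ almost everywhere, and we put $b=\infty$.

We claim that the trace of $\bw$ equals $\phi\be^+=\phi\be^-$ with $\phi\ge0$, and that for $0\le\zeta\in C_c^\infty(B_1)$
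\begin{equation}\label{liminf}
\liminf\int\zeta\cE_k(\bw_k)\ge I(w):=\int\zeta\Big(|\nabla w|^2+|\nabla\bq|^2+\frac{2|\bq|^2}{x_n^2}\Big)+\int_{B_1'}\zeta\,b\,w^{3/2},
\end{equation}
where $\infty\cdot0=0$. Outside a strip $\{|t|<\delta\}$ the integrands converge by Step 1. By Fatou's lemma it suffices to show, for almost every $x'$, that the trace has the stated form and that
\begin{equation}\label{line}
\liminf\int_{-\delta}^\delta\big(|\partial_t\bw_k|^2+G_k(x,\bw_k)\big)dt\ge b\,\phi^{3/2}.
\end{equation}
Passing to a subsequence, for almost every $x'$ the left side is finite and $\bw_k\to\bw$ in $L^2$ on the segment over $x'$. Fix such an $x'$ and a subsequence realising the lower limit. Then the convergence on the segment is uniform.

At $t=\pm\sqrt\eta\,\tau$ we have $X_k:=\bu_k/\eta\to\frac12\tau^2\be^\pm+\bw(x',0)$, locally uniformly in $\tau\ge0$, and
$$G_k\,|dt|=2\eta^{-1/2}\big(|X_k|-X_k\cdot\omega^\pm\big)\,d\tau.$$
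So the limit of $X_k$ is a nonnegative multiple of $\be^\pm$ for every $\tau>0$. This gives the form of the trace.

Suppose $\phi>0$. Let $\bz_k^\pm(\tau)$ be $\eta^{-1/4}$ times the component of $\bw_k(x',\pm\sqrt\eta\,\tau)$ orthogonal to $\omega^\pm|_{t=0}$. The component of $X_k$ orthogonal to $\omega^\pm$ is $\eta^{1/4}(\bz_k^\pm+o(1))$. Hence for each $R$ the integral in \eqref{line} is at least
$$(1-o(1))\sum_\pm\int_0^R\Big(|(\bz_k^\pm)'|^2+\frac{|\bz_k^\pm|^2}{\phi+\tau^2/2}\Big)d\tau-o(1).$$
At $t=0$ we have $\omega^\pm\cdot\theta_k=\pm\frac12|\theta_k|^2$, and therefore
$$(\bz_k^-(0)-\bz_k^+(0))\cdot\theta_k=(\phi+o(1))\,\eta^{-1/4}|\theta_k|^2.$$
Thus $|\bz_k^+(0)|^2+|\bz_k^-(0)|^2\ge\frac12(\phi^2-o(1))\eta^{-1/2}|\theta_k|^2$. Rescaling $\tau$ by $\sqrt\phi$ and letting $R\to\infty$ gives \eqref{line}. In particular $\phi=0$ if $b=\infty$.

{\bf Step 4: Minimality of $w$ when $b\ne\infty$.}
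Here $\be^+=\be^-=:\be$. Let $\tilde w$ be smooth with positive trace $\phi$, and let $Y$ be smooth with compact support and $Y(0)=1$. For $\pm t\ge0$ set
$$\tilde\bw_k=\tilde w(x',t)\,\omega^\pm+\bz_k,\qquad\bz_k=\bq(x',t)\mp\tfrac12\phi\,\theta_k\,Y\big(|t|/\sqrt{\eta\phi}\big).$$
The two expressions for $\tilde\bw_k$ agree at $t=0$. By Step 2, $(\bv_k+\eta\tilde\bw_k)\cdot\omega^\pm=(1+o(1))(t^2/2+\eta\phi)$ uniformly on the support of $\zeta$. Hence
$$G_k(x,\tilde\bw_k)\le(1+o(1))\frac{|\bz_k|^2}{t^2/2+\eta\phi}.$$
The term containing $Y$ is supported in a shrinking strip, so the mixed terms in the energy tend to zero. Its own energy per unit area tends to $\frac12|\bT|^2\phi^{3/2}$ times the integral in the definition of $c_*$. By density and a diagonal argument, for every $\tilde w\in W^{1,2}_{\rm loc}$ with nonnegative trace there are $\tilde\bw_k\to\tilde w\be+\bq$ in $L^2(\operatorname{supp}\zeta)$ with $\limsup\int\zeta\cE_k(\tilde\bw_k)\le I(\tilde w)$.

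Now let $\tilde w-w$ have compact support, and let $0\le\zeta\le1$ equal $1$ on it. Compare $\bw_k$ with $\zeta\tilde\bw_k+(1-\zeta)\bw_k$. Since $|\nabla\zeta||\tilde\bw_k-\bw_k|\to0$ in $L^2$, convexity gives
$$\int\zeta\big(\cE_k(\bw_k)+2\bff_k\cdot\bw_k\big)\le\int\zeta\big(\cE_k(\tilde\bw_k)+2\bff_k\cdot\tilde\bw_k\big)+o(1).$$
By \eqref{liminf}, $w$ locally minimises $J_b(w)+2\sum_\pm\int_{B_1^\pm}(\bff^\pm\cdot\be)w$.

{\bf Step 5: Decomposition.}
Let $P^\pm$ be the polynomials divisible by $x_n^2$ with $\Delta P^\pm=\bff^\pm\cdot\be^\pm$. The function $P$ equal to $P^\pm$ on $B_1^\pm$ is $C^{1,1}$. Put $\by^\pm=2x_n^{-2}(P^\pm\be^\pm+\bq)$. In the two-sided case the odd part of $w-P$ is harmonic in $B_1$, so it has the form $x_ng$. The even part $h$ is a $b$-minimiser by Steps 3 and 4. In the one-sided case $w-P$ has zero trace, and $x_ng$ is its odd extension from $B_1^+$. Equation \eqref{lineq} holds in $B_1^\pm$ by Step 1, and in $B_1$ by analyticity.
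\end{proof}

\section{Technical tools}\label{stools}

We use the following results of \cite[Sections 3--5]{ASUW}.
\begin{itemize}
\item \emph{Compactness.} Bounded sequences of solutions subconverge in $C^1_{\rm loc}$ to solutions.
\item \emph{Non-degeneracy.} If $x\in\overline{\{|\bu|>0\}}$, then $\sup_{B_r(x)}|\bu|\ge r^2/2n$.
\item \emph{Quadratic growth.} If $|\bu|\le M$ in $B_1$ and $z\in\Gamma_0(\bu)\cap B_{3/4}$, then $|\bu|\le Cr^2$ and $|\nabla\bu|\le Cr$ in $B_r(z)$ for $r\le1/16$, with $C=C(n,m,M)$.
\item \emph{Monotonicity.} The function
$$W(\bu,z,r)=\int_{B_1}\big(|\nabla\bu_{z,r}|^2+2|\bu_{z,r}|\big)-2\int_{\partial B_1}|\bu_{z,r}|^2$$
is nondecreasing in $r$. If it is constant on $(0,R)$, then $(x-z)\cdot\nabla\bu=2\bu$ in $B_R(z)$.
\end{itemize}
Set $r_0=1/100$. The first lemma is the analogue of a classical scalar estimate; see \cite{C}.

\begin{lem}\label{area}
Let $|\bu|\le M$ in $B_1$, $z\in\Gamma_0(\bu)\cap\overline{B_{1/2}}$ and $\rho\le r\le r_0$. Then $\Gamma_0(\bu)\cap B_r(z)$ is covered by $C(r/\rho)^{n-1}$ balls of radius $\rho$, where $C=C(n,m,M)$. In particular its $\cH^{n-1}$-measure is at most $Cr^{n-1}$.
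\end{lem}

\begin{proof}
The vector $\bz$ of difference quotients of $\bu$ in the coordinate directions satisfies $\bz\cdot\Delta\bz\ge0$. Hence $\mu=\Delta|\nabla\bu|$ is a nonnegative measure. For $y\in\Gamma_0(\bu)\cap B_{3/4}$ and $t\le1/16$, the mean of $|\nabla\bu|$ over $\partial B_t(y)$ equals $c_n\int_0^t\mu(B_\tau(y))\tau^{1-n}d\tau$. It lies between $ct$ and $Ct$, by non-degeneracy, subharmonicity and quadratic growth. For $t\le1/32$ this gives first $\mu(B_t(y))\le Ct^{n-1}$, and then $\mu(B_t(y))\ge ct^{n-1}$. Now count the points of a maximal $\rho$-separated set.
\end{proof}

\begin{lem}\label{scale}
Let $\bu$ be $\eta$-flat in $B_1$ with $\eta<1$, and let $z\in\Gamma(\bu)\cap B_{3/4}$. Then $|d(z)|\le C\sqrt\eta$, and $\bu$ is $C\eta r^{-2}$-flat in $B_r(z)$ for $r\le1/4$.
\end{lem}

\begin{proof}
We may assume that $\eta$ is small. The bound on $d(z)$ follows from $|\bv(z)|\le\eta$ and, in the one-sided case, from non-degeneracy. For the second statement use $d(z+r\,\cdot)/r$ and $\ba^\pm(z+r\,\cdot)$, which still satisfy \eqref{coef} and \eqref{resid}.
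\end{proof}

\begin{lem}[Cone splitting]\label{split}
Given $M,\eps,\eta_1>0$ there is $\delta\in(0,1/4)$ with the following property. If $\bu$ is a solution in $B_4$ with $|\bu|\le M$, and $\bu$ is not $\eta_1$-flat in $B_1$, then
$$\{x\in\Gamma_0(\bu)\cap\overline{B_{1/2}}:\ W(\bu,x,2)-W(\bu,x,2\delta)\le\delta\}$$
lies within distance $\eps$ of an affine subspace of dimension $n-2$.
\end{lem}

\begin{proof}
Otherwise let $\delta\to0$. In each counterexample choose $n$ points of the set, each at distance at least $\eps$ from the affine span of the preceding ones. The limit solution satisfies $(x-x^i)\cdot\nabla\bu=2\bu$ in $B_{3/2}$ for affinely independent points $x^1,\dots,x^n$, and is nonzero by non-degeneracy. So it equals $\frac12d_+^2\be^++\frac12d_-^2\be^-$ with $d=\nu\cdot(x-x^1)$, $|\nu|=|\be^+|=1$ and $|\be^-|\in\{0,1\}$. This is an $\eta$-model for every $\eta$, a contradiction.
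\end{proof}

A \emph{piece} of $\bu$ in an open set $U$ is a map $\bu'$ which, near each point of $U$, coincides either with $\bu$ or with $0$. It is a solution, $\Gamma_0(\bu')\subset\Gamma_0(\bu)$, and pieces of $\bu'$ are pieces of $\bu$.

\section{The thin limit problem}\label{sthin}

For a $b$-minimiser $h$, let $Z(h)$ be the set of points of the plane in every neighbourhood of which $h$ takes both signs. We say that $h$ has \emph{infinite order} at $z$ if $\sup_{B_r(z)}|h|=O(r^L)$ for every $L$. Let $Z^*(h)$ consist of the points of $Z(h)$ which are not of infinite order.

For $b\neq\infty$, minimality is equivalent to the inequality
\begin{equation}\label{vi}
\int\nabla h\cdot\nabla\big(\zeta(\tilde h-h)\big)+\frac34\int_{\{x_n=0\}}b\sqrt h\,\zeta(\tilde h-h)\ge0
\end{equation}
for all $\tilde h$ with nonnegative trace and all cut-off functions $\zeta\ge0$. It implies that $h$ is harmonic off the plane and that $h_\pm$ are subharmonic. With $\tilde h=0$ it bounds $J_b(h)$ locally by $C\|h\|_{L^2}^2$.

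Suppose that $h_j$ are $b_j$-minimisers in a ball, bounded in $L^2$, and that $b_j$ tends uniformly to a constant $b_0\in[0,\infty]$. By the preceding remarks a subsequence converges to a $b_0$-minimiser $h_0$, in $L^2_{\rm loc}$ and locally uniformly off the plane.

\begin{lem}\label{stable}
In this situation, if $h_0\not\equiv0$ and $z_j\in Z(h_j)$ converge to an interior point $z$, then $z\in Z(h_0)$.
\end{lem}

\begin{proof}
For small $r$, let $\bar h_j$ be harmonic in $B_r^+(z)$, equal to $0$ on the flat part of the boundary and to $h_j$ on the rest. Then $\bar h_j\to\bar h_0$ in $C^1$ near $z$. If $h_0\ge0$ near $z$, Hopf's lemma gives $h_j\ge\bar h_j\ge0$ in a fixed smaller half-ball for large $j$. This is a contradiction.

Suppose $h_0\le0$ near $z$. Then $h_0\le-c|x_n|$ in some $B_{2r}(z)$, and $(h_j)_+\to0$ uniformly there. So $h_j\le-c|x_n|+o(1)$. For $y\in B'_r(z)$ consider the harmonic function
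$$\Phi=\frac{c}{nr}\big(|x'-y'|^2-(n-1)x_n^2\big).$$
For large $j$, independent of $y$, we have $h_j\le\Phi$ on $\partial B_r(y)$. The competitor $\min(h_j,\Phi)$ shows that $h_j\le\Phi$ in $B_r(y)$. Hence the trace of $h_j$ vanishes on $B_r'(z)$. By Hopf's lemma $h_j=\bar h_j\le0$ in a fixed smaller half-ball, again a contradiction.
\end{proof}

\begin{lem}\label{nohom}
If $b\in(0,\infty)$ is constant, every $2$-homogeneous $b$-minimiser vanishes.
\end{lem}

\begin{proof}
Write $\Delta h=\psi(x')\otimes\delta_0(x_n)$, where $\psi$ is a $1$-homogeneous distribution. Adding the inequalities \eqref{vi} for $h$ and a tangential translate shows that their difference $f$ satisfies $\int\nabla f\cdot\nabla(\zeta f)\le0$. So tangential derivatives $\partial_eh$ belong to $W^{1,2}_{\rm loc}$, and by homogeneity
$$\int_{B_1}|\nabla\partial_eh|^2\le\int_{\partial B_1}(\partial_eh)^2.$$
The first nonzero Steklov eigenvalue of $B_1$ is $1$, with linear eigenfunctions. Thus if $\partial_eh$ has mean zero on $\partial B_1$, it is linear, and $\partial_e\psi=0$. These $e$ form a subspace of the plane of codimension at most one. After a rotation, $\psi=\alpha x_1+\alpha'|x_1|$.

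Test $\Delta h$ with $\zeta(|x|)(|x'|^2-(n-1)x_n^2)$. The result is zero by homogeneity, so $\alpha'=0$. Then $h-\frac\alpha2x_1|x_n|$ is harmonic, and the trace of $h$ is a polynomial. By \eqref{vi}, $\psi\le\frac34b\sqrt h$, with equality where $h>0$. So the trace vanishes on $\{\alpha x_1\le0\}$, hence everywhere. Then $\psi\le0$, so $\alpha=0$ and $h=0$.
\end{proof}

\begin{prop}\label{dim}
For every $b$-minimiser $h$ in $B_1$, the set $Z^*(h)$ has dimension at most $n-2$.
\end{prop}

\begin{proof}
Assume $h\not\equiv0$.

{\bf Step 1: If $b\equiv0$ or $b=\infty$, then $\dim Z(h)\le n-2$.}
In the interior of the zero set of the trace, $Z(h)$ lies in the zero set of $\partial_nh(x',0+)$. This function is analytic and does not vanish on any open set. Other points of $Z(h)$ occur only if $b\equiv0$. They are free boundary points of a solution of the Signorini problem, and these have locally finite $\cH^{n-2}$-measure by \cite[Theorem 1.1]{FoS}.

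In the remaining case $\dim\{b=0\}\le n-2$. Consider a point of $Z^*(h)\cap\{b>0\}$, say the origin, and define
$$H(r)=r^{1-n}\int_{\partial B_r}h^2,\quad P(r)=r^{2-n}\int_{B_r'}b\,h^{3/2},\quad E(r)=r^{2-n}\int_{B_r}|\nabla h|^2+P(r).$$

{\bf Step 2: $H(r)/r^4$ tends to $0$ or to $\infty$.}
Outer and inner variations give, for almost every small $r$,
$$rH'=2E-\tfrac12P,\qquad rE'=2r^{1-n}\int_{\partial B_r}(x\cdot\nabla h)^2+(1+O(r))P.$$
Put $\mu=2-Kr$ and $F=e^{2Kr}r^{-4}(E-\mu H)$, a variant of the functional in \cite{W}. Then
$$e^{-2Kr}r^5F'=2r^{1-n}\int_{\partial B_r}(x\cdot\nabla h-\mu h)^2+\big(\tfrac12Kr+O(r)\big)P+KrH.$$
For large $K$ all three terms are nonnegative.

Suppose that $H(r_j)/r_j^4$ has a positive finite limit for some $r_j\to0$. Then $F(0+)$ is finite, and $h(r_j\,\cdot)/r_j^2$ is bounded in $W^{1,2}(B_1)$. A weak limit is a $b(0)$-minimiser, nonzero on $\partial B_1$, and $2$-homogeneous by the formula for $F'$. This contradicts Lemma \ref{nohom}. The claim follows by continuity of $H$.

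{\bf Step 3: Doubling.}
Let $\Theta(r)^2=r^{-n}\int_{B_r}h^2$. The function $h(r\,\cdot)/\Theta(r)$ is a minimiser with coefficient $r\Theta(r)^{-1/2}b(r\,\cdot)$, which tends to $\infty$ or to $0$ by Step 2. We claim that $\Theta(2r)/\Theta(r)$ is bounded as $r\to0$.

If $H/r^4\to\infty$, the upper bound on $F$ gives $E\le3H$ for small $r$. So $rH'\le6H$, and the claim follows.

Let $H/r^4\to0$. As the order is finite, there is a non-integer $L$ such that $\Theta(2r)\le2^L\Theta(r)$ for arbitrarily small $r$. It suffices to show that, for small $r$, this inequality implies $\Theta(r)\le2^L\Theta(r/2)$. If not, we obtain an $\infty$-minimiser in $B_2$ with $\Theta(1)=1$, $\Theta(2)\le2^L$ and $\Theta(1/2)\le2^{-L}$. Its odd reflection is harmonic, so $\Theta(r)^2=\sum c_jr^{2j}$ with $c_j\ge0$. This gives the contradiction
$$2\ge4^{-L}\Theta(2)^2+4^L\Theta(1/2)^2=\sum c_j(4^{j-L}+4^{L-j})>2.$$

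{\bf Step 4: Federer's argument.}
Suppose $\cH^s(Z^*(h)\cap\{b>0\})>0$ for some $s>n-2$. Then there are a point $z$ of this set and $r_j\to0$ with $\cH^s_\infty(Z(h)\cap B_{r_j}(z))\ge cr_j^s$. By Step 3, the normalised rescalings at $z$ subconverge in $B_2$ to a nonzero $0$-minimiser or $\infty$-minimiser $h_0$. Lemma \ref{stable} gives $\cH^s_\infty(Z(h_0)\cap\overline{B_1})>0$, contradicting Step 1.
\end{proof}

\section{Improvement of flatness}\label{simp}

Fix a flat sequence converging as in Theorem \ref{lin}, and a point $z\in\overline{B'_{1/2}}$. In this section constants may depend on the limit and on $z$, but not on $k$.

We call $z$ \emph{good} if there are a neighbourhood $U$ of $z$ and, for large $k$, at most two pieces $\bu'$ of $\bu_k$ in $U$, such that:
\begin{itemize}
\item the sets $\Gamma_0(\bu')$ cover $\Gamma_0(\bu_k)\cap U$;
\item for every sufficiently small $r$ and all $k\ge k(r)$, each $\bu'$ is $r^{N-1}\eta_k$-flat in $B_r(y)$ for every $y\in\Gamma_0(\bu')\cap B_r(z)$.
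\end{itemize}
The next three lemmas show that \emph{every $z\notin Z^*(h)$ is good}.

\begin{lem}\label{inf}
If $h$ has infinite order at $z$, then $z$ is good.
\end{lem}

\begin{proof}
Let $\bar g,\bar\by^\pm$ be the Taylor polynomials of degree $N$ of $g,\by^\pm$ at $z$. Build $\tilde\bv_k$ from $\tilde d=d+\eta\bar g$ and $\tilde\ba^\pm=\ba^\pm+\eta\bar\by^\pm$. By \eqref{lineq}, we have uniformly
$$\frac{\Delta(\frac12\tilde d^2\tilde\ba^\pm)-\omega(\tilde\ba^\pm)}{\eta}\to\Delta\big(x_n\bar g\,\be^\pm+\tfrac12x_n^2\bar\by^\pm\big)-(\bar\by^\pm)^\perp-\bff^\pm=O(|x-z|^N).$$
Also $(\bu_k-\tilde\bv_k)/\eta$ converges in $L^2$ to a function which is $O(|x-z|^{N+2})$. By \eqref{kato} and the mean value inequality in $B_{4r}(z)$, we get $|\bu_k-\tilde\bv_k|\le Cr^{N+2}\eta$ in $B_{2r}(z)$ for $k\ge k(r)$.

Rescale $B_r(y)$ to $B_1$, where $y\in\Gamma_0(\bu_k)\cap B_r(z)$. By Lemma \ref{scale}, $\tilde d(y)/r\to0$. The left side of \eqref{coef} becomes at most $r^j(\eta^{j/N}+C\eta)\le(Cr^N\eta)^{j/N}$. Thus $\bu_k$ is $Cr^N\eta$-flat in $B_r(y)$, with $C$ independent of $r$.
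\end{proof}

\begin{lem}[Separation]\label{sep}
If $h\not\equiv0$ and $h\le0$ near $z$, then $z$ is good.
\end{lem}

\begin{proof}
Near $z$ the trace of $h$ vanishes, so $h=|x_n|h_1$ with $h_1$ analytic. By Hopf's lemma $\beta:=-h_1(z)>0$. Put $\tilde d=d+\eta g(z)$ and
$$\bV=\tfrac12(\tilde d-\beta\eta)_+^2\ba^++\tfrac12(\tilde d+\beta\eta)_-^2\ba^-,\qquad F=|\bu_k-\bV|.$$
Then $|\Delta\bV-\omega(\bV)|\le C\eta$, and $F/\eta$ converges in $L^2$ to a function which is $O(|x-z|^2)$. In the strip $\Sigma=\{|\tilde d|<\beta\eta\}$ we have $F=|\bu_k|$. Using \eqref{kato} we find $C_1$ such that, for small $r$ and $k\ge k(r)$,
$$F\le C_1r^2\eta\ \text{ in }B_{2r}(z),\qquad\Delta F\ge\chi_\Sigma-C_1\eta\ \text{ in }\{F>0\}.$$

Let $K=(4n+4)C_1$ and fix $r\le\beta/8K$. Define an even $C^{1,1}$ function $\varphi$ by $\varphi(0)=0$, $\varphi''=\frac12$ for $|t|<\beta\eta/2$, and $\varphi''=-K\eta$ otherwise. Then $\varphi\ge0$ on $[-2r,2r]$. For $y\in B_r(z)$ with $|\tilde d(y)|<\beta\eta/2$, set
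$$\Phi=\varphi(\tilde d-\tilde d(y))+C_1\eta|x-y|^2.$$
For large $k$ we have $\Phi\ge0$ and $\Delta\Phi\le\chi_\Sigma-C_1\eta$ in $B_r(y)$, and $\Phi\ge F$ on $\partial B_r(y)$. The maximum principle in $\{F>\Phi\}$ gives $F(y)=0$.

So $\bu_k=0$ in $B_r(z)\cap\{|\tilde d|<\beta\eta/2\}$, and $\bu_k^\pm=\bu_k\chi_{\{\pm\tilde d>0\}}$ are pieces in $B_r(z)$. There $(\bu_k^\pm-\frac12d_\pm^2\ba^\pm)/\eta\to\bw\chi_{\{\pm x_n>0\}}$ in $L^2$. Since $x_nh_1$ is harmonic, $g\pm h_1$ satisfies \eqref{lineq} near $z$. The proof of Lemma \ref{inf} now applies to each piece, with the one-sided model $\frac12d_\pm^2\ba^\pm$ and with $g\pm h_1$ in place of $g$.
\end{proof}

\begin{lem}[Overlap]\label{over}
If $h\not\equiv0$ and $h\ge0$ near $z$, then some neighbourhood of $z$ is disjoint from $\Gamma_0(\bu_k)$ for large $k$. In particular $z$ is good.
\end{lem}

\begin{proof}
Replace $d$ by $d+\eta g(z)$, and $\eta$ by a constant multiple. This gives a two-sided flat sequence for which, by Hopf's lemma,
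\begin{equation}\label{hopf}
\bw\cdot\be^\pm\ge3c|x_n|\quad\text{in $B_1^\pm$ near $z$},\qquad c>0.
\end{equation}
We write $\bu$ for $\bu_k$ and take $k$ large.

{\bf Step 1:} \emph{Let $y\in B_{3/4}$, and let $\xi$ be a unit vector with $\xi\cdot\omega^\pm(y)\ge\eta^{1/5}$ for both signs. Then $\bu\cdot\xi\ge-\eta^3$ in $B_{\eta^{1/5}/2}(y)$.}

In $B_{\eta^{1/5}}(y)$ we have $\bu\cdot\xi\ge\frac18\eta^{1/5}d^2-\eta$. So $(\bu\cdot\xi)_-$ is supported there in the strip $\{|d|\le3\eta^{2/5}\}$. It is subharmonic by \eqref{system}. By the mean value inequality, its supremum over $B_r(y)$ halves whenever $r$ decreases by $C\eta^{2/5}$. This can be repeated a multiple of $\eta^{-1/5}$ times.

{\bf Step 2:} \emph{If $\be^+\ne\be^-$, then for each $K$ we have $|\bu|\le C_K\eta^{1.9}$ in $B_{3/4}\cap\{|d|\le K\eta^{0.95}\}$.}

Let $\gamma=18/19$. There are $\rho,\delta_0>0$ with the following property. Suppose a solution is within $\delta\le\delta_0$, in $B_1$, of a two-sided $\delta$-model with $d(0)=0$ and $|\omega^+(0)-\omega^-(0)|\ge\frac12|\be^+-\be^-|$. Then it is within $\rho^\gamma\delta$ of the same model in $B_\rho$. Indeed, for a flat sequence of such pairs, Theorem \ref{lin} gives $b=\infty$. Its limit is therefore bounded by $C|x_n|$ in $B_{1/2}$, with $C=C(n,m,N)$. By \eqref{kato} the normalised differences are eventually at most $C\rho$ in $B_\rho$, and we choose $\rho$ with $C\rho<\rho^\gamma$.

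Apply this repeatedly at a point $y\in B_{7/8}\cap\{d=0\}$, starting from $B_{1/8}(y)$. Each rescaling multiplies $\delta$ by $\rho^{\gamma-2}$, and $1/(2-\gamma)=0.95$. We obtain $|\bu-\bv_k|\le C\eta r^\gamma\le Cr^2$ in $B_r(y)$ for $\eta^{0.95}\le r\le1/8$, which proves the claim.

Using Step 1 if $\be^+=\be^-$ and Step 2 otherwise, we conclude that for $x,y\in B_{3/4}$
\begin{equation}\label{bdry}
\bu(x)\cdot\omega^\pm(y)\ge-C_K\eta^{1.9}\quad\text{if }|d(x)|\le K\eta^{0.95},\ |x-y|\le\eta^{3/4}.
\end{equation}

{\bf Step 3:} \emph{In a fixed neighbourhood of $z$,}
\begin{equation}\label{lower}
\bu\cdot\omega^\pm\ge\tfrac12d^2|\ba^\pm|+\tfrac c2\eta|d|-C\eta^{1.9}\quad\text{on }\{\pm d\ge0\}.
\end{equation}

Let $t=\pm d>0$ and $w_k=\bw_k\cdot\omega^\pm$. Interior estimates give $|\nabla\bw_k|\le C/t$. Since $(\omega(\bu)-\omega^\pm)\cdot\omega^\pm\le0$, equation \eqref{wk} yields $\Delta w_k\le1+C\kappa/t$. Fix a small $r$, let $|y'-z'|<r$, and consider
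$$\Phi=ct+Lt^2+L\kappa\,t\log t-2r^{-2}|x'-y'|^2-C\eta^{0.9}$$
in $\{|x'-y'|<r,\ 0<t<c/L\}$. If $L=L(r)$ is large, then $\Delta\Phi\ge\Delta w_k$. We have $\Phi\le w_k$ on the bottom by \eqref{bdry}, on the lateral boundary because $w_k\ge-1$, and on the top by \eqref{hopf}. Hence $\Phi\le w_k$ inside. Take $x'=y'$. Since $\kappa\log\eta\to0$, we have $\kappa t|\log t|\le o(1)t+\eta^{0.9}$, and \eqref{lower} follows.

{\bf Step 4: Reflection.}
Suppose that $z_k\in\Gamma_0(\bu_k)$ and $z_k\to z$ along a subsequence. By \eqref{lower}, $|d(z_k)|\le C\eta^{0.95}$. Take orthonormal coordinates with origin $z_k$ and $x_n$-axis along $\nabla d(z_k)$. Let $\xi^\pm=\omega^\pm(0)$, $\lambda=|\nabla d(0)|$ and $R=\eta^{3/4}$. Since $|\Delta\bu|\le1$, the function
$$F(x)=\bu(x',x_n)\cdot\xi^++\bu(x',-x_n)\cdot\xi^--x_n^2$$
is superharmonic.

In $B_R$ we have $d=d(0)+\lambda x_n+O(R^2)$, and $|\ba^\pm|=\lambda^{-2}+O(R)$ by \eqref{norm}. By quadratic growth, $\bu\cdot(\xi^\pm-\omega^\pm)=O(R^3)$. For a large fixed $K$, use \eqref{lower} where $x_n\ge K\eta^{0.95}$ and \eqref{bdry} elsewhere. This gives
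$$F\ge\tfrac c2\eta x_n-C\eta^{1.9}\quad\text{in }B_R^+.$$

On $B_R'$ there is a better bound, since $F=\bu\cdot(\xi^++\xi^-)$ there. If $|\xi^++\xi^-|\ge2\eta^{1/5}$, Step 1 with $\xi=\omega(\xi^++\xi^-)$ gives $F\ge-2\eta^3$. Otherwise $\be^+\ne\be^-$, and Step 2 gives $F\ge-C\eta^{2.1}$.

By the minimum principle, on the positive $x_n$-axis
$$F\ge\tfrac c2\eta x_n-C\eta^{2.1}-C\eta^{1.9}x_n/R.$$
At $x_n=\eta^{1.05}$ this is at least $\frac c4\eta^{2.05}$. But quadratic growth gives $F\le C\eta^{2.1}$ there, a contradiction.
\end{proof}

\section{A decay estimate}\label{sdecay}

Fix $s$ and $\sigma>0$ with $s-2\sigma>n-2$, and choose $N$ with $(N-1)\sigma\ge2$.

A \emph{cell} of $\bu$ is a tuple $Q=(S,z,r,\bu',\eta)$, where $0<\eta\le1$, $\bu'$ is a piece of $\bu$ in $B_r(z)$ which is $\eta$-flat there, and $z\in S\subset\Gamma_0(\bu')\cap\overline{B_{r/2}(z)}$. A \emph{subdivision} of $Q$ is a finite family of cells whose sets have union $S$.

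\begin{thm}\label{decay}
There is $\eta_0=\eta_0(n,m,s,\sigma,N)\in(0,1)$ such that every cell $(S,z,r,\bu',\eta)$ with $\eta\le\eta_0$ has a subdivision into cells of $\bu'$ with
$$\eta_0r\le r_i\le r/4,\qquad\sum_ir_i^s\eta_i^\sigma\le\tfrac12r^s\eta^\sigma.$$
\end{thm}

\begin{proof}
By scaling, let $z=0$ and $r=1$. Suppose that the statement fails with $\eta_0=1/k$ for cells $(S_k,0,1,\bu_k,\eta_k)$. By Lemma \ref{scale}, after rotations and along a subsequence, we have a flat sequence converging as in Theorem \ref{lin}. By Lemmas \ref{inf}--\ref{over} and Proposition \ref{dim}, all points of $\overline{B'_{1/2}}$ outside a set of dimension at most $n-2$ are good.

Let $\eps>0$ be small. By Vitali's lemma, cover the good points by balls $B_{r/4}(y)$, with $y$ good and $r<\eps$ sufficiently small for $y$, so that $\sum r^{n-1}\le C(n)$. Cover the other points by balls $B_{r/4}(y)$ with $r<\eps$ and $\sum r^{s-2\sigma}\le\eps$. Finitely many of all these balls cover $\overline{B'_{1/2}}$. By Lemma \ref{scale} they cover $S_k$ for large $k$.

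For a ball of the first kind, take the pieces $\bu'$ from the definition of a good point. For a ball of the second kind, take $\bu'=\bu_k$. Each nonempty set $S_k\cap B_{r/4}(y)\cap\Gamma_0(\bu')$ defines a cell of radius $r$, centred at any of its points. Its flatness is $r^{N-1}\eta_k$ in the first case, and $Cr^{-2}\eta_k$ in the second by Lemma \ref{scale}. Since $s+(N-1)\sigma\ge n$, we get $\sum r_i^s\eta_i^\sigma\le C\eps\eta_k^\sigma$, with $C$ independent of $\eps$. For small $\eps$ and large $k$ this is a contradiction.
\end{proof}

\begin{prop}\label{tree}
Let $\bu$ be a solution with $|\bu|\le M$ in $B_1$. There are finitely many cells with $r=r_0$ and $\eta=1$, whose sets have union $\Gamma_0(\bu)\cap\overline{B_{1/2}}$, and which can be subdivided indefinitely so that the cells of all generations satisfy
$$\sum_Qr_Q^s\eta_Q^\sigma\le C.$$
Along every descending chain of cells, $\rho_0r_j\le r_{j+1}\le r_j$ and $r_{j+2}\le r_j/4$. If $\eta_j\le\eta_0$, then $\bu'_{j+1}$ is a piece of $\bu'_j$. The constants $C$ and $\rho_0>0$ depend only on $n,m,s,\sigma,N,M$.
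\end{prop}

\begin{proof}
Start with at most $C(n)$ cells. Give $Q=(S,z,r,\bu',\eta)$ the weight
$$r^s\eta^\sigma e^{K\Lambda},\qquad\Lambda=\sup_{x\in S}W(\bu,x,2r).$$
By quadratic growth, $|\Lambda|\le C$ and $|\bu_{z,r}|\le C$ in $B_4$. By monotonicity, $\Lambda$ does not increase when $S$ and $r$ decrease. It suffices to subdivide each cell so that the total weight is at least halved.

If $\eta\le\eta_0$, use Theorem \ref{decay}. Now let $\eta>\eta_0$, and put $\eta_1=2^{-1/\sigma}\eta_0$. If $\bu$ is $\eta_1$-flat in $B_r(z)$, use the single cell $(S,z,r,\bu,\eta_1)$.

Otherwise apply Lemma \ref{split} to $\bu_{z,r}$, with $\eps<1/4$. The points of $S$ with $W(\bu,x,2r)-W(\bu,x,2\delta r)\le\delta$ can be divided among $C\eps^{2-n}$ cells of radius $\eps r$. The other points can be divided among $C\delta^{-n}$ cells of radius $\delta r$, in which $\Lambda$ has dropped by at least $\delta$. In all these cells we take the piece $\bu$ and flatness $1$. The ratio of new to old weight is at most
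$$C(n)\,\eta_0^{-\sigma}\big(\eps^{s+2-n}+\delta^{-n}e^{-K\delta}\big).$$
Choose first $\eps$, which determines $\delta$, and then $K$, so that this is at most $1/2$.
\end{proof}

\section{Regularity}\label{sreg}

Throughout this section $\bu$ solves \eqref{system} in $B_1$, $|\bu|\le M$, and $l\ge1$ is an integer. Put $L=l+\frac12$.

\begin{definition}
Let $x\in\Gamma_0(\bu)\cap\overline{B_{1/2}}$ and $0<\rho\le1/2$. We say that $\bu$ \emph{has an expansion of size $\rho$} at $x$ if there are unit vectors $\nu,\be$ and a polynomial $\bT(y)=\frac12(y\cdot\nu)^2\be+O(|y|^3)$ of degree at most $l+2$, such that $|D^j\bT(0)|\le1$ for $j\ge3$ and
$$|\bu_{x,\rho}(y)-\bT(y)|\le|y|^{L+2}\quad\text{for $y\in B_1$ with }y\cdot\nu\ge|y|/2.$$
Let $E_\rho$ be the set of points of $\Gamma_0(\bu)\cap\overline{B_{1/2}}$ without such an expansion.
\end{definition}

\begin{thm}\label{exp}
Let $t>n-2$ and $0<p<t-n+2$. Then $E_\rho$ is covered by balls $B_{r_i}(z_i)$, with $z_i\in\Gamma_0(\bu)\cap\overline{B_{1/2}}$ and $r_i\le r_0$, such that
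$$\sum_ir_i^t\le C(n,m,l,t,p,M)\,\rho^p.$$
In particular $\dim\bigcap_\rho E_\rho\le n-2$, and $\cH^{n-1}(E_\rho)\le C\rho^p$ for every $p\in(0,1)$.
\end{thm}

\begin{proof}
The last sentence follows from the first statement and Lemma \ref{area}. Take $s=t-p$ and $0<\sigma\le p/L$ with $s-2\sigma>n-2$, and apply Proposition \ref{tree}. Given $R>0$, call a cell \emph{bad} if $\eta_Q>(r_Q/R)^L$. A bad cell satisfies $r_Q^p\le R^p\eta_Q^\sigma$, so
$$\sum_{Q\ \rm bad}r_Q^t\le CR^p.$$
It remains to show that $\bu$ has an expansion of size $cR$ at every point $x$ which belongs to the set of no bad cell.

Choose an infinite descending chain of cells containing $x$. Rescale so that $x=0$ and $R=1$. Then $\eta_j\le r_j^L$ along the chain, and its first cell has radius at least $1$. Let $j_0$ be the first index with $r_j\le c_1$, where $c_1$ is a small constant, so that $r_{j_0}\ge\rho_0c_1$. For $j\ge j_0$ let $\bv_j$ be the model of the $j$-th cell, scaled back to $B_{r_j}(z_j)\supset B_{r_j/2}$.

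A \emph{side} of $\bv_j$ is a pair $(\bq,\nu)$ with $\bq=\frac12d^2\ba^\pm\not\equiv0$ and $\nu=\pm\nabla d(z_j)$. Put $\kappa_j=r_j^{L/N}$. By Lemma \ref{scale}, \eqref{coef} and \eqref{norm}, we have in $B_{r_j/2}$
\begin{equation}\label{side}
\pm d=y\cdot\nu+O(\kappa_jr_j),\qquad\bq=\tfrac12(y\cdot\nu)^2\be+O(\kappa_jr_j^2)
\end{equation}
for a unit vector $\be$. On the convex set $K_j(\nu)=\{y\in B_{r_j/2}:y\cdot\nu\ge\rho_0r_j/8\}$ we therefore have $\bv_j=\bq$ and $|\bu'_j|\ge cr_j^2$. Hence
\begin{equation}\label{close}
\bu=\bu_j',\qquad|\bu-\bq|\le r_j^{L+2}\qquad\text{in }K_j(\nu).
\end{equation}

Let $(\bq',\nu')$ be a side of $\bv_{j+1}$. Since $\bu'_{j+1}$ is a piece of $\bu'_j$, we have $\bu_j'=\bu$ and $|\bu_j'|\ge cr_j^2$ on $K_{j+1}(\nu')$. So $\bv_j$ does not vanish there, and coincides there with the polynomial of one of its sides $(\bq,\nu)$. As the degrees are bounded, we obtain
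\begin{equation}\label{chain}
\sup_{B_{r_j}}|\bq-\bq'|\le Cr_j^{L+2},\qquad|\nu-\nu'|\le C\kappa_j.
\end{equation}
The second inequality follows from the first and \eqref{side}. The alternative $\nu\approx-\nu'$ is excluded because $\pm d>0$ on $K_{j+1}(\nu')$.

Each model has one or two sides. By K\"onig's lemma there is a sequence of sides $(\bq_j,\nu_j)$, $j\ge j_0$, whose consecutive terms satisfy \eqref{chain}. The radii decay geometrically, so $\nu_j\to\nu$, with $|\nu_j-\nu|\le1/4$ if $c_1$ is small. Moreover
$$|D^i(\bq_j-\bq_{j+1})(0)|\le Cr_j^{L+2-i}.$$
Sum these from $j$ to $\infty$ if $i\le l+2$, and from $j_0$ to $j$ if $i\ge l+3$. We find a polynomial $\bT$ of degree at most $l+2$, with coefficients bounded by $C$, such that $|\bq_j-\bT|\le Cr_j^{L+2}$ in $B_{r_j}$. By \eqref{side}, $\bT=\frac12(y\cdot\nu)^2\be+O(|y|^3)$ for a unit vector $\be$.

Every $y$ with $0<|y|<r_{j_0}/2$ and $y\cdot\nu\ge|y|/2$ lies in some $K_j(\nu_j)$. There \eqref{close} gives $|\bu(y)-\bT(y)|\le C|y|^{L+2}$. Rescaling by a small constant factor turns all the constants $C$ into $1$.
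\end{proof}

We recall from \cite[Theorem 1.2]{FK} that near each regular point the free boundary is an analytic hypersurface, and that $\bu|_{\{|\bu|>0\}}$ extends analytically across it. Only this qualitative statement is used.

\begin{thm}[A priori regularity]\label{main}
For every $l\ge1$ and $0<p<1$,
$$\int_{\cR_\bu\cap B_{1/2}}\big(|\nabla^{l-1}A|+|D^{l+2}\bu|\big)^{p/l}\,d\cH^{n-1}\le C(n,m,l,p,M).$$
\end{thm}

\begin{proof}
Let $x\in\cR_\bu\cap B_{1/2}\setminus E_\rho$, and let $\bar\bu$ be the analytic extension near $x$. Close to $x$, the map $\bu$ is nonzero in the cone of the expansion. So $\bT$ is the Taylor polynomial of $\bar\bu_{x,\rho}$, and $|D^j\bar\bu(x)|\le\rho^{2-j}$ for $3\le j\le l+2$.

The function $\psi=\partial_\nu\bar\bu\cdot\be$ vanishes on $\cR_\bu$ near $x$, and $\nabla\psi(x)=\nu$. Implicit differentiation gives $|\nabla^{l-1}A(x)|\le C\rho^{-l}$.

Thus the set where $(|\nabla^{l-1}A|+|D^{l+2}\bu|)^{1/l}>C/\rho$ is contained in $E_\rho$. By Theorem \ref{exp} its measure is at most $C\rho^{(1+p)/2}$. The total area is bounded by Lemma \ref{area}. Integrating the distribution function proves the theorem.
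\end{proof}

A \emph{graph of size $\rho$} is the image under a rigid motion of $\{(\rho x',\rho\gamma(x')):|x'|<1\}$, where $\|\gamma\|_{C^{l+1}}\le1$.

\begin{thm}\label{graphs}
Let $0<p<1$ and $0<\rho<1$. There are at most $C\rho^{1-n}$ graphs of size $\rho$ which cover $\Gamma_0(\bu)\cap B_{1/2}$ up to a set of $\cH^{n-1}$-measure at most $C\rho^p$, where $C=C(n,m,l,p,M)$. Up to a set of dimension at most $n-2$, the set $\Gamma_0(\bu)\cap B_{1/2}$ is covered by countably many $C^{l+1}$-hypersurfaces.
\end{thm}

\begin{proof}
By Theorem \ref{exp} and Lemma \ref{area}, it suffices to cover $\Gamma_0(\bu)\cap B_{1/2}\setminus E_\rho$ by $C\rho^{1-n}$ graphs of size $c\rho$, for $\rho\le1/2$. By Lemma \ref{area} we can divide this set into $C\rho^{1-n}$ parts of diameter less than $c\rho$, on each of which $\nu$ varies by at most $1/10$.

Consider one part and rescale so that $\rho=1$. Let $\bT_x$ be the polynomial of the expansion at $x$, translated to $x$. For two points $x,y$ at distance $\delta$, both cones contain $B_\delta(x+10\delta\nu(x))$. Therefore
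$$|D^j(\bT_x-\bT_y)(x)|\le C\delta^{L+2-j},\qquad0\le j\le l+2.$$
Whitney's extension theorem gives $\bar\bu$ with these jets and $\|\bar\bu\|_{C^{l+2,1/2}}\le C$. Take $\nu,\be$ from one point of the part. Then $\partial_\nu\bar\bu\cdot\be$ vanishes on the whole part and has gradient $\nu$ at that point. For small $c$, the implicit function theorem gives the required graph.
\end{proof}

\section{Appendix}

We show that the range $p<1$ is optimal. The construction of planar solutions by conformal maps is classical; see \cite{S}.

\begin{prop}\label{example}
For all $n\ge2$ and $m\ge1$ there are uniformly bounded solutions $\bu_j$ in $B_1$ and numbers $\lambda_j\to\infty$ such that
$$\cH^{n-1}\big(\cR_{\bu_j}\cap B_{1/2}\cap\{|A|>\lambda_j\}\big)\ge c\,\frac{\log\lambda_j}{\lambda_j}.$$
Consequently $A$ admits no a priori bound in $L^1$ or in weak $L^1$, and Theorem \ref{graphs} fails for $p=1$.
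\end{prop}

\begin{proof}
We take $\bu_j=U(x_1,x_2)\be$ with $|\be|=1$ and $U\ge0$. Let $j$ be large and $\eps=e^{-5j}$. In the strip $0<\operatorname{Im}\zeta<2$ define
$$\Phi(\zeta)=\zeta+\eps G(\zeta),\qquad G(\zeta)=i\big(1-e^{-2ij\zeta}\big)\sqrt{1+e^{4ij\zeta}},$$
with the principal root. The function $G$ has period $\pi/j$, and on the real axis
$$G=\begin{cases}-\sqrt8\,\sin(j\zeta)\sqrt{\cos2j\zeta},&|j\zeta|\le\pi/4,\\ i\sqrt8\,\sin(j\zeta)\sqrt{-\cos2j\zeta},&\pi/4\le j\zeta\le3\pi/4.\end{cases}$$
Hence $\operatorname{Re}G'\ge-3j$ there, while $|G'|\le Cje^{4j}$ on $\{\operatorname{Im}\zeta=2\}$. The boundary singularities of $G'$ are of order $-1/2$, so the minimum principle applies and gives $\operatorname{Re}\Phi'>0$. Thus $\Phi$ is univalent. It maps the real axis onto the graph of
$$\gamma(x_1)=\sqrt8\,\eps\,|\sin jx_1|\,(\cos2jx_1)_-^{1/2},$$
and the strip onto a region above this graph which contains $\{\gamma<x_2<3/2\}$.

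With $\zeta=\Phi^{-1}(x_1+ix_2)$, the Cauchy--Riemann equations show that there is a function $U$ with
$$\nabla U=(x_1-\operatorname{Re}\zeta,\ \operatorname{Im}\zeta),\qquad\Delta U=1.$$
On the arcs where $\gamma>0$ we have $\nabla U=0$. On each segment between two arcs, $\partial_2U=0$, while $\partial_1U=\eps G(\zeta)$ is first positive and then negative. Its integral over the segment is $\int\eps G(1+\eps G')\,d\zeta=0$. So we can normalise $U$ to vanish on all the arcs. Then $U>0$ on the open segments, and also above the graph because $\partial_2U>0$.

Extend $U$ by zero to $\{0\le x_2<\gamma\}$, and evenly in $x_2$. Then $U\in C^1$, $0\le U\le C$ and $\Delta U=\chi_{\{U>0\}}$ in $B_1$. The free boundary consists of the smooth ovals
$$x_2^2=-8\eps^2\sin^2(jx_1)\cos(2jx_1),\qquad\cos 2jx_1\le0,$$
and all its points are regular.

Put $\delta=j\eps^2$. Dilated by $1/\delta$ about a point on the $x_1$-axis, an oval converges smoothly, as $j\to\infty$, to a parabola $X_2^2=\pm8X_1$. So each of the at least $cj$ such points in $B_{1/4}$ lies on an arc of length $c\delta$ with curvature greater than $\lambda_j:=c/\delta$. Since $\log\lambda_j\le10j$, the estimate follows.

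Finally, the second fundamental forms of two $C^2$-hypersurfaces agree, up to sign, almost everywhere on their intersection. So graphs of size $\rho=C/\lambda_j$ meet $\{|A|>\lambda_j\}$ in a null set, and leave uncovered a set of measure at least $c\rho|\log\rho|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASUW} J. Andersson, H. Shahgholian, N. N. Uraltseva, G. S. Weiss, \emph{Equilibrium points of a singular cooperative system with free boundary}, Adv. Math. 280 (2015), 743--771; arXiv:1309.2624.

\bibitem{C} L. A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998), 383--402.

\bibitem{CN} J. Cheeger, A. Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. 66 (2013), 965--990.

\bibitem{DTW} L. Du, X. Tang, C. Wang, \emph{Optimal regularity of solutions to a singular cooperative system}, arXiv:2609.13604.

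\bibitem{ESW} S. Eberle, H. Shahgholian, G. S. Weiss, \emph{The structure of the regular part of the free boundary close to singularities in the obstacle problem}, arXiv:2204.03337.

\bibitem{EE} N. Edelen, M. Engelstein, \emph{Quantitative stratification for some free-boundary problems}, Trans. Amer. Math. Soc. 371 (2019), 2043--2072.

\bibitem{FRS} A. Figalli, X. Ros-Oton, J. Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020), 181--292.

\bibitem{FS} A. Figalli, J. Serra, \emph{On the fine structure of the free boundary for the classical obstacle problem}, Invent. Math. 215 (2019), 311--366.

\bibitem{FoS} M. Focardi, E. Spadaro, \emph{On the measure and the structure of the free boundary of the lower dimensional obstacle problem}, Arch. Ration. Mech. Anal. 230 (2018), 125--184; arXiv:1703.00678.

\bibitem{FK} M. Fotouhi, H. Koch, \emph{Higher regularity of the free boundary in a semilinear system}, Math. Ann. 388 (2024); arXiv:2212.13321.

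\bibitem{FZ} F. Franceschini, W. Zato\'n, \emph{$C^\infty$ partial regularity of the singular set in the obstacle problem}, arXiv:2102.00923.

\bibitem{NV} A. Naber, D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017), 131--227.

\bibitem{SY} O. Savin, H. Yu, \emph{Regularity of the singular set in the fully nonlinear obstacle problem}, arXiv:1905.02308.

\bibitem{S} D. G. Schaeffer, \emph{Some examples of singularities in a free boundary}, Ann. Scuola Norm. Sup. Pisa 4 (1977), 133--144.

\bibitem{W} G. S. Weiss, \emph{A homogeneity improvement approach to the obstacle problem}, Invent. Math. 138 (1999), 23--50.

\end{thebibliography}
\end{document}
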